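\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sph}{\mathbb S^{2n+1}}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}

\begin{document}

\title[Stability of Sobolev inequalities on the Heisenberg group]{Stability of Sobolev inequalities of all orders on the Heisenberg group with constants sharp up to a factor 40}
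\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_{s,Q}$ be the best stability constant for the Sobolev inequality of order $s$ on the Heisenberg group of homogeneous dimension $Q$. For every $Q$ and every $0<s<Q/2$, and for complex-valued functions, we prove that
\[
\frac1{40}\cdot\frac{4s}{Q+2s+4}\le C_{s,Q}\le\frac{4s}{Q+2s+4}
\]
(see Theorem 1.1). A lower bound of the optimal order in $Q$ was previously known for $s=1$ and real-valued functions. We also determine the stability constant of the Hardy-Littlewood-Sobolev (HLS) inequality up to an absolute factor for all conformal indices (see Theorem 1.3), and we prove a dimension-free stability estimate for the log-Sobolev inequality on the CR sphere (see Theorem 1.4). The proof uses neither rearrangement nor a flow. It applies the second variation argument of Frank and Lieb to a penalized HLS functional.
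\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the size of the stability constant for Sobolev inequalities on the Heisenberg group, as a function of both the dimension and the order.

Brezis and Lieb \cite{BrLi} asked whether the deficit in the sharp Sobolev inequality on $\R^n$ controls the distance to the extremal functions. Bianchi and Egnell \cite{BE} showed that it does, and Chen, Frank and Weth \cite{CFW} treated all orders $0<s<n/2$. These proofs use compactness and give no value for the constant. Its dependence on the dimension was found by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for $s=1$, and by Chen, Lu and Tang \cite{CLT2,CLT3} for the other orders.

\begin{thmA}
For each $s>0$ there is $\beta_s>0$ such that, for $n>2s$ and real-valued $U\in\dot H^s(\R^n)$,
\[
\|(-\Delta)^{s/2}U\|_2^2-\mathcal S_{s,n}\|U\|_{\frac{2n}{n-2s}}^2\ge\frac{\beta_s}{n}\inf_h\|(-\Delta)^{s/2}(U-h)\|_2^2 .
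\]
Here $\mathcal S_{s,n}$ is the sharp constant and $h$ runs over the extremal functions.
\end{thmA}

The proofs of Theorem A rest on rearrangement inequalities, which are not available on the Heisenberg group.

We write $\Hn=\C^n\times\R$, $n\ge1$, with product $(z,t)(z',t')=(z+z',t+t'+2\im z\cdot\overline{z'})$, dilations $\delta(z,t)=(\delta z,\delta^2t)$, homogeneous norm $|(z,t)|=(|z|^4+t^2)^{1/4}$ and homogeneous dimension $Q=2n+2$. For $a>0$ put
\[
\mathcal M^{a}=\{cH(\delta(u_0^{-1}u))^{a}:\ c\in\C,\ \delta>0,\ u_0\in\Hn\},\qquad H(z,t)=\big((1+|z|^2)^2+t^2\big)^{-1/4}.
\]
The first order Sobolev inequality on $\Hn$ is due to Folland and Stein \cite{FS}, and its sharp form to Jerison and Lee \cite{JL}. Frank and Lieb \cite{FL} obtained the sharp HLS inequality for all indices.

\begin{thmB}
Let $0<\lambda<Q$. For all $f\in L^{\frac{2Q}{2Q-\lambda}}(\Hn)$,
\[
\iint_{\Hn\times\Hn}\frac{\overline{f(u)}f(v)}{|u^{-1}v|^\lambda}\,du\,dv\le B_{\lambda,Q}\|f\|_{\frac{2Q}{2Q-\lambda}}^2,\qquad
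B_{\lambda,Q}=\Big(\frac{\pi^{n+1}}{2^{n-1}n!}\Big)^{\lambda/Q}\frac{n!\,\Gamma(\frac{Q-\lambda}2)}{\Gamma(\frac{2Q-\lambda}4)^2}.
\]
Equality holds exactly for $f\in\mathcal M^{2Q-\lambda}$.
\end{thmB}

For $0<s<Q/2$ let $\mathcal L_s$ be the conformally invariant fractional power of the sublaplacian \cite{BFM,FL}. Up to a positive factor, which plays no role here, it is the inverse of convolution with $|u|^{2s-Q}$, and $\mathcal L_1=-\Delta_{\Hn}$. Let $S^s(\Hn)$ be the completion of $C_c^\infty(\Hn;\C)$ in the norm $\|U\|_{S^s}=\langle U,\mathcal L_sU\rangle^{1/2}$. The dual form of Theorem B is the sharp Sobolev inequality $\|U\|_{S^s}^2\ge\mathcal S_{s,Q}\|U\|^2_{2Q/(Q-2s)}$, whose extremal set is $\mathcal M^{Q-2s}$. We denote by $C_{s,Q}$ the largest constant such that
\begin{equation}\label{eq:stab}
\|U\|_{S^s}^2-\mathcal S_{s,Q}\|U\|_{\frac{2Q}{Q-2s}}^2\ge C_{s,Q}\inf_{h\in\mathcal M^{Q-2s}}\|U-h\|_{S^s}^2\qquad\text{for all }U\in S^s(\Hn).
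\end{equation}

An inequality of this form was proved by Loiudice \cite{Lo} for $s=1$ and by Liu and Zhang \cite{LZ} for general $s$, in both cases by compactness. For $s=1$ and real-valued functions, Tang, Zhang and Zhang \cite{TZZ} showed that the best constant is attained and is strictly smaller than $4/(Q+6)$. The closest result to ours is the following theorem of Chen, Lu, Tang and Wang \cite{CLTW}, who replaced rearrangement by the CR Yamabe flow.

\begin{thmC}
There is $\beta_0>0$, independent of $Q$, such that for $s=1$ and real-valued $U$, inequality \eqref{eq:stab} holds with the constant $\beta_0/Q$.
\end{thmC}

They deduced the corresponding HLS estimate for $\lambda=Q-2$, and left the other orders open for lack of a suitable flow. We know of no earlier explicit lower bound for $C_{s,Q}$ when $s\neq1$. Our main result covers all orders, with one numerical constant.

\begin{theorem}\label{thm:sob}
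For every $n\ge1$ and every $0<s<Q/2$,
\[
\frac1{40}\cdot\frac{4s}{Q+2s+4}\le C_{s,Q}\le\frac{4s}{Q+2s+4}.
\]
\end{theorem}

\begin{remark}
In particular $\frac{s}{30Q}\le C_{s,Q}\le\frac{4s}{Q}$ on the whole range, including $s\to0$ and $s\to Q/2$. For $s=1$ we get $C_{1,Q}\ge\frac1{10(Q+6)}$, so Theorem C holds with $\beta_0=1/25$. The upper bound is the usual spectral one \cite{LZ}; the new part is the lower bound. We do not find the exact value of $C_{s,Q}$. The factor $40$ is not optimized, but by \cite{TZZ} it cannot be replaced by $1$.
\end{remark}

For the HLS inequality the optimal order is $\lambda(Q-\lambda)/Q^2$.

\begin{theorem}\label{thm:hls}
Let $0<\lambda<Q$ and $p=\frac{2Q}{2Q-\lambda}$. The largest constant $C^{HLS}_{\lambda,Q}$ such that
\[
\|f\|_p^2-B_{\lambda,Q}^{-1}\iint_{\Hn\times\Hn}\frac{\overline{f(u)}f(v)}{|u^{-1}v|^\lambda}\,du\,dv\ge C^{HLS}_{\lambda,Q}\inf_{h\in\mathcal M^{2Q-\lambda}}\|f-h\|_p^2
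\]
for all $f\in L^p(\Hn;\C)$ satisfies
\[
\frac1{40}\le\frac{(2Q-\lambda)(2Q-\lambda+4)}{2\lambda(Q-\lambda)}\,C^{HLS}_{\lambda,Q}\le\frac52 .
\]
\end{theorem}

Since our bounds are uniform in $s$, we may let $s\to0$. This gives a remainder term in the log-Sobolev inequality of \cite{FL}. Here and below, $d\xi$ is the uniform probability measure on the CR sphere $\Sph\subset\C^{n+1}$.

\begin{theorem}\label{thm:log}
If $f\in L^2(\Sph;\C)$ and the double integral below is finite, then
\begin{multline*}
\frac{\Gamma(\frac Q4)\Gamma(\frac Q4+1)}{n!}\iint\frac{|f(\xi)-f(\eta)|^2}{|1-\xi\cdot\bar\eta|^{Q/2}}\,d\xi\,d\eta-\int|f|^2\log\frac{|f|^2}{\|f\|_2^2}\,d\xi\\
\ge\frac1{40}\inf_{c\in\C,\,|\zeta|<1}\big\|f-c\,|1-\xi\cdot\bar\zeta|^{-Q/2}\big\|_2^2 .
\end{multline*}
\end{theorem}

We do not treat the other endpoint $s=Q/2$. There Chen and Lu \cite{CL} have proved the stability of the CR Moser-Onofri inequality with the sharp constant.

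We now describe the proof. We work with the HLS inequality on the sphere and subtract from its logarithmic deficit a concave function of the relative squared distance to the extremals. If the resulting functional had a negative infimum, a minimizing sequence would be almost stable under multiplication by $1+(\tau,x)$, $\tau\in\R^Q$. We show that the trace of the second variation in $\tau$ is negative, which is a contradiction. The distance is not a smooth function, because the nearest extremal need not be unique. We therefore find an explicit neighborhood of the extremals in which it is unique, and make the penalty constant outside this neighborhood. The neighborhood does not shrink as $Q\to\infty$. It does shrink as $s\to Q/2$, and there we add an estimate obtained by cutting the sphere with a random hyperplane.

The test functions and the sign of their trace come from Frank and Lieb \cite{FL}; see also \cite{HW}. Their mechanism was recently used for constrained Beckner inequalities by Gui, Li, Wei and Ye \cite{GLWY}, and for the Bianchi-Egnell constant on $\R$ with $s$ close to $1/2$ by Peteranderl, Wei and Wu \cite{PWW}. The authors of \cite{PWW} also mention a direct second variation of the stability quotient, which they set aside because the distance is not smooth. Penalization is familiar from the selection principle of Cicalese and Leonardi \cite{CiLe}. The hyperplane estimate combines Aubin's use of the center of mass \cite{Au} with Rietz's Gaussian projection \cite{Ri}. The transfer of stability by duality goes back to Carlen \cite{Ca}.

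In Section 2 we derive the global stability on the sphere from two lemmas, which are proved in Section 3. Section 4 contains the proofs of Theorems \ref{thm:sob}, \ref{thm:hls} and \ref{thm:log}.

\section{The local estimates imply the global stability}

\subsection{The inequality on the CR sphere}
Fix $0<s<Q/2$ and put
\begin{gather*}
N=n+1,\qquad \alpha=\frac{N-s}2,\qquad\beta=\frac{N+s}2,\qquad p=\frac N\beta,\qquad q=\frac N\alpha,\\
\rho=\frac\alpha\beta=p-1,\qquad\theta=\frac s\beta=2-p,\qquad\kappa=\frac{s}{\beta+1}=\frac{4s}{Q+2s+4}.
\end{gather*}
Thus $N\ge2$, $\beta>N/2$ and $0<\kappa<\theta<1$. We identify $\C^N$ with $\R^{2N}$, write $(\cdot,\cdot)$ for the Euclidean product, and denote by $x=(x_1,\dots,x_{2N})$ the real coordinates of $\xi\in\Sph$, with $x_1=\re\xi_1$. Let $\langle f,g\rangle=\int\bar fg\,d\xi$. Let $f_{j,k}$ be the component of $f$ in the space $\mathcal H_{j,k}$ of spherical harmonics of bidegree $(j,k)$, and write $f_0=f_{0,0}=\int f\,d\xi$. Define
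\[
Kf(\xi)=k_s\int\frac{f(\eta)\,d\eta}{|1-\xi\cdot\bar\eta|^{2\alpha}},\qquad k_s=\frac{\Gamma(\beta)^2}{\Gamma(N)\Gamma(s)},\qquad \I[f]=\langle f,Kf\rangle,
\]
and, for $\zeta\in\C^N$ with $|\zeta|<1$,
\[
J_\zeta=\Big(\frac{1-|\zeta|^2}{|1-\xi\cdot\bar\zeta|^2}\Big)^N,\qquad h_\zeta=J_\zeta^{1/p},\qquad g_\zeta=J_\zeta^{1/q}.
\]
We use the following facts from \cite{FL} and \cite{BFM}.

\begin{enumerate}
\item[(F1)] $K$ acts on $\mathcal H_{j,k}$ as multiplication by $\mu_{j,k}=\frac{(\alpha)_j(\alpha)_k}{(\beta)_j(\beta)_k}$, where $(a)_j=\Gamma(a+j)/\Gamma(a)$. Moreover $\I[f]\le\|f\|_p^2$, with equality exactly for the multiples of the $h_\zeta$.
\item[(F2)] The Jacobians $J_\Phi$ of the CR automorphisms $\Phi$ of $\Sph$ are the functions $J_\zeta$. The map $f\mapsto f^\Phi=J_\Phi^{1/p}f\circ\Phi$ satisfies $Kf^\Phi=J_\Phi^{1/q}(Kf)\circ\Phi$. It preserves $\|f\|_p$ and $\I[f]$, and these maps permute the $h_\zeta$ transitively. In particular $Kh_\zeta=g_\zeta$ and $\I[h_\zeta]=\|g_\zeta\|_q=1$.
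\item[(F3)] For every $f\in L^p$ there is $\Phi$ such that $\int x\,|f^\Phi|^p\,d\xi=0$.
\item[(F4)] The Cayley transform carries Theorem B with $\lambda=Q-2s$ to $\I[f]\le\|f\|_p^2$. It carries the Sobolev inequality to $\E[u]\ge\|u\|_q^2$, where $\E[u]=\sum\mu_{j,k}^{-1}\|u_{j,k}\|_2^2$, with extremals $cg_\zeta$. In each case the deficit and the squared distance are multiplied by the same constant.
\end{enumerate}

For $f\in L^p\setminus\{0\}$ set
\[
S(f)=\sup_{|\zeta|<1}|\langle g_\zeta,f\rangle|^2,\qquad d(f)^2=\inf_{c,\zeta}\I[f-ch_\zeta]=\I[f]-S(f),\qquad t(f)=\frac{d(f)^2}{\I[f]}.
\]
These quantities are conformally invariant, and $S^{1/2}$ is $1$-Lipschitz on $L^p$. The supremum is attained, since $g_\zeta\to0$ weakly in $L^q$ as $|\zeta|\to1$. By (F2) we can always arrange that $S(f)=|f_0|^2$. If moreover $f$ is real and $S(f)>0$, differentiation at $\zeta=0$ gives $f_{1,0}=f_{0,1}=0$.

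All our lower bounds follow from the next theorem.

\begin{theorem}\label{thm:sphere}
For every $f\in L^p(\Sph;\C)$,
\begin{equation}\label{eq:main}
\|f\|_p^2-\I[f]\ge\frac{\kappa}{39}\,d(f)^2 .
\end{equation}
\end{theorem}

The proof needs two lemmas, which are established in Section 3. Put $\omega_0=0$ and
\[
\omega_j=j(N+j-1)\Big(\frac1{\alpha+j-1}+\frac1{\beta+j}\Big)\quad(j\ge1),\qquad
\gamma_{j,k}=\frac{\omega_j+\omega_k}{2(N+j+k-1)} .
\]
For fixed $n$ and $s$ the $\gamma_{j,k}$ are bounded. Let $G[f]=\sum\gamma_{j,k}\mu_{j,k}\|f_{j,k}\|_2^2$, and let $G_2[f]$ and $G_{\ge3}[f]$ be the parts of this sum with $j+k=2$ and $j+k\ge3$. The first lemma is an explicit form of the key inequality of \cite{FL}.

\begin{lemma}\label{lem:trace}
For every $f\in L^p$,
\[
\sum_{l=1}^{2N}\I[x_lf]=\rho\,\I[f]+\theta\,G[f],\qquad G[f]\ge\tfrac12\min\{1,\alpha^{-1}\}\,d(f)^2 .
\]
\end{lemma}

For $\tau\in\R^{2N}$ write $f_\tau=(1+(\tau,x))f$. Define $\Lambda>0$ by
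\begin{equation}\label{eq:Lambda}
1+\Lambda^2=\frac N{\alpha\beta}+\frac{3N}{N+1}=3+\frac1\alpha+\frac1\beta-\frac3{N+1}<3+\frac1\alpha .
\end{equation}
The last inequality holds because $\beta>N/2\ge(N+1)/3$.

\begin{lemma}\label{lem:local}
Let $f\in L^p$ be real-valued with $f_{1,0}=f_{0,1}=0$, and let $r=f-f_0$.
\begin{enumerate}
\item[(i)] The vector $\bb=(\langle x_lf,Kf\rangle)_{l}$ satisfies $|\bb|^2\le2\,\I[r]\,G_{\ge3}[f]$.
\item[(ii)] Suppose that $f_0=1$, $\|f\|_p\le L$, and that $y=\I[r]^{1/2}$ satisfies $\Lambda y\le1-1/L$. Then there are a constant $C=C(n,s,L)$ and a symmetric matrix $\mathsf B$ with $\|\mathsf B\|\le C$ such that
\[
S(f_\tau)\le1+(\tau,\mathsf B\tau)+C|\tau|^3\quad\text{for }|\tau|\le\frac1C,\qquad
\tr\mathsf B\le\rho+\frac{2\theta\,G_2[f]}{\kappa(1-\Lambda y)} .
\]
\end{enumerate}
\end{lemma}

\subsection{The second variation of the penalized functional}

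\begin{proposition}\label{prop:pen}
Let $t_0=\min\{\frac15,\frac{\alpha}{3\alpha+1}\}$. For every real-valued $f\in L^p\setminus\{0\}$,
\[
\frac{\|f\|_p^2}{\I[f]}-1\ge\frac{5\kappa}{32}\min\{t(f),t_0\}.
\]
\end{proposition}

\begin{proof}
Set
\[
\psi(t)=\frac{15\kappa}{32}\Big(t-\frac{2t^{3/2}}{3\sqrt{t_0}}\Big),\qquad\Psi(t)=\psi(\min\{t,t_0\}).
\]
The function $\psi$ increases on $[0,t_0]$ and decreases afterwards. Hence $\Psi$ is nondecreasing and $\Psi\ge\psi$. Also $\Psi(t)\ge\frac{5\kappa}{32}\min\{t,t_0\}$. It is therefore enough to show that
\[
\J(f)=\log\frac{\|f\|_p^2}{\I[f]}-\Psi(t(f))
\]
is nonnegative on real-valued functions. This functional is conformally invariant, homogeneous of degree zero, and bounded below by (F1).

Suppose that $\J_*=\inf\J<0$, and take a minimizing sequence $f^{(i)}$ with $\I[f^{(i)}]=1$. Then $\|f^{(i)}\|_p$ is bounded. We may assume that $t(f^{(i)})\to t$, and $t>0$ by (F1). We are still free to apply an automorphism to each $f^{(i)}$, and we do so below. All numbers, vectors and matrices that we then attach to $f=f^{(i)}$ are bounded. We pass to a subsequence along which they converge, and use the same letters for the limits. All error terms are uniform in $i$. By Lemma \ref{lem:trace}, the limit $G$ is positive.

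Let $\cc=\|f\|_p^{-p}\int x|f|^p\,d\xi$ and $\bb=(\langle x_lf,Kf\rangle)_l$. Taylor's formula gives
\begin{align*}
\log\|f_\tau\|_p^2&=\log\|f\|_p^2+2(\cc,\tau)+\frac{\rho}{\|f\|_p^{p}}\int(\tau,x)^2|f|^p\,d\xi-p(\cc,\tau)^2+O(|\tau|^3),\\
\I[f_\tau]&=1+2(\bb,\tau)+(\tau,\mathsf E\tau),
\end{align*}
where $\tr\mathsf E=\rho+\theta G$ by Lemma \ref{lem:trace}. Since $|x|=1$, we obtain
\begin{equation}\label{eq:T0}
\log\frac{\|f_\tau\|_p^2}{\I[f_\tau]}=\log\|f\|_p^2+2(\cc-\bb,\tau)+T_0(\tau)+O(|\tau|^3),
\end{equation}
where $T_0$ is a quadratic form with $\tr T_0=-\theta G-p|\cc|^2+2|\bb|^2$.

We use the following observation twice. Suppose that for $\tau$ in a fixed small ball,
\[
\limsup_i\J(f^{(i)}_\tau)\le\J_*+(\mathbf a,\tau)+T(\tau)+C|\tau|^3
\]
with a quadratic form $T$. Since the left side is at least $\J_*$, we must have $\mathbf a=0$ and $\tr T\ge0$.

\emph{Case 1: $t>t_0$.} By (F3) we arrange that $\cc=0$. For small $\tau$ and large $i$ we have $t(f^{(i)}_\tau)>t_0$, so the penalty is constant. The observation and \eqref{eq:T0} give $\bb=0$ and $-\theta G\ge0$, a contradiction.

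\emph{Case 2: $t\le t_0$.} We arrange that $f_0=S(f)^{1/2}$, so that $f_{1,0}=f_{0,1}=0$ and $G=G_2+G_{\ge3}$. Put $m=1-t$ and $y=\sqrt{t/m}$. By \eqref{eq:Lambda} we have $\Lambda^2<(1-t_0)/t_0$, and hence
\begin{equation}\label{eq:tube}
\Lambda y<\sqrt{t/t_0}\le1 .
\end{equation}
So Lemma \ref{lem:local}(ii) applies to $f/f_0$ for large $i$. It yields
\[
t(f_\tau)=1-\frac{S(f_\tau)}{\I[f_\tau]}\ge t+2m(\bb,\tau)-m\big[(\tau,(\mathsf B-\mathsf E)\tau)+4(\bb,\tau)^2\big]-C|\tau|^3 .
\]
Let $\sigma=m\psi'(t)\ge0$. Since $\Psi$ is nondecreasing, $\Psi\ge\psi$, and $\psi$ is smooth near $t$,
\[
-\Psi(t(f_\tau))\le-\psi(t)-2\sigma(\bb,\tau)+\sigma(\tau,(\mathsf B-\mathsf E)\tau)+\big(4\sigma-2m^2\psi''(t)\big)(\bb,\tau)^2+C|\tau|^3 .
\]
Add this to \eqref{eq:T0}. As $\psi(t)=\Psi(t)$ in the limit, the observation applies. The linear term gives $\cc=(1+\sigma)\bb$. Using $2+4\sigma-p(1+\sigma)^2=\theta(1+2\sigma)-p\sigma^2$, the trace condition becomes
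\begin{equation}\label{eq:trace}
0\le-(1+\sigma)\theta G+\sigma(\tr\mathsf B-\rho)+\big[\theta(1+2\sigma)-p\sigma^2-2m^2\psi''(t)\big]|\bb|^2 .
\end{equation}

By \eqref{eq:tube}, $\psi'(t)\le\frac{15\kappa}{32}(1-\Lambda y)$. Lemma \ref{lem:local}(ii) therefore gives
\[
\sigma(\tr\mathsf B-\rho)\le m\psi'(t)\,\frac{2\theta G_2}{m\kappa(1-\Lambda y)}\le\frac{15}{16}\,\theta G_2 .
\]
Lemma \ref{lem:local}(i) gives $|\bb|^2\le2tG_{\ge3}$. Since $t\le\frac15$, we have $2t(1+2\sigma)\le2t+\sigma$ and $(1-2t)/m^2=1-(t/m)^2\ge\frac{15}{16}$. Consequently
\[
-4m^2t\,\psi''(t)=\frac{15}{16}\,\kappa m^2\sqrt{t/t_0}\le\kappa(1-2t).
\]
Inserting these bounds in \eqref{eq:trace}, we find
\[
0\le-\frac{\theta}{16}\,G_2-(\theta-\kappa)(1-2t)\,G_{\ge3}.
\]
This is impossible, because $\kappa<\theta$ and $G_2+G_{\ge3}>0$.
\end{proof}

If $\alpha\ge\frac13$, then $t_0\ge\frac16$ and $\min\{t,t_0\}\ge t/6$ for $0\le t\le1$. Since $\frac5{192}>\frac1{39}$, this proves \eqref{eq:main} for real-valued $f$ and $\alpha\ge\frac13$.

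\subsection{Orders close to \texorpdfstring{$Q/2$}{Q/2}}

\begin{proposition}\label{prop:cut}
If $\alpha\le1$, $f$ is real-valued and $\I[f]=1$, then
\[
4^{1/q}\|f\|_p^2-1\ge\frac{2\rho}{\pi}+\frac\theta\pi\,t(f).
\]
\end{proposition}

\begin{proof}
By (F3) we may assume that $\int x|f|^p\,d\xi=0$. Let $e$ be a standard Gaussian vector in $\R^{2N}$, let $\chi$ be the indicator function of $\{(e,x)>0\}$, and put $\nu=\|f\|_p^{-p}\int\chi|f|^p\,d\xi$. Expanding the quadratic form, and then using (F1) and the concavity of $\nu^{2/p-1}$, we get
\begin{align*}
\I[(\chi-\nu)f]+\nu(1-\nu)\I[f]&=(1-\nu)\I[\chi f]+\nu\I[(1-\chi)f]\\
&\le\nu(1-\nu)\big(\nu^{2/p-1}+(1-\nu)^{2/p-1}\big)\|f\|_p^2\\
&\le\nu(1-\nu)\,4^{1/q}\|f\|_p^2 .
\end{align*}
Thus $\I[(\chi-\nu)f]\le\frac14(4^{1/q}\|f\|_p^2-1)$. On the other hand $\mathbb E[e_l\chi]=x_l/\sqrt{2\pi}$, and so $\mathbb E[e_l\nu]=0$ by the centering. Bessel's inequality for the orthonormal system $e_1,\dots,e_{2N}$ and Lemma \ref{lem:trace} give
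\[
\mathbb E\,\I[(\chi-\nu)f]\ge\frac1{2\pi}\sum_l\I[x_lf]\ge\frac1{2\pi}\Big(\rho+\frac\theta2\,t(f)\Big).\qedhere
\]
\end{proof}

Now let $\alpha<\frac13$, let $f$ be real-valued with $\I[f]=1$, and write $\delta=\|f\|_p^2-1$ and $t=t(f)$. If $t\le t_0$, then \eqref{eq:main} follows from Proposition \ref{prop:pen}. If $t>t_0$, that proposition and $t_0\ge\alpha/2$ give $\kappa\alpha\le\frac{64}5\delta$. Since $1/q=\alpha/N\le\frac16$, convexity gives $4^{1/q}\le1+1.56\,\alpha/N\le1.26$. Also $2\rho/\pi\ge0.63\,\alpha/N$. Proposition \ref{prop:cut} now implies
\[
\frac\theta\pi\,t\le1.26\,\delta+\frac\alpha N .
\]
We have $\theta=1-\alpha/\beta\ge\frac45$, so $N\theta\ge\frac85$. Multiplying by $\kappa/\theta<1$, we obtain
\[
\frac{\kappa t}\pi\le1.26\,\delta+\frac58\cdot\frac{64}5\,\delta=9.26\,\delta .
\]
As $9.26\,\pi<39$, inequality \eqref{eq:main} holds for all real-valued $f$ and all $s$.

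\subsection{From real-valued functions to complex-valued functions}
Write $f=f'+if''$ with $f'$ and $f''$ real. Multiplication of $f$ by $e^{i\vartheta}$ does not affect \eqref{eq:main}, and for $\vartheta=\pi$ it exchanges the positive and negative parts $f''_\pm$. By continuity in $\vartheta$ we may assume that $\|f''_+\|_p=\|f''_-\|_p$. The kernel of $K$ is positive, so (F1) gives
\[
\I[f'']\le\I[f''_+]+\I[f''_-]\le2^{1-2/p}\|f''\|_p^2=2^{-s/N}\|f''\|_p^2 .
\]
Since $\kappa\le2s/N$, we have $2^{s/N}-1\ge\frac{\log2}{2}\kappa\ge\kappa/39$. The reverse Minkowski inequality in $L^{p/2}$ gives $\|f\|_p^2\ge\|f'\|_p^2+\|f''\|_p^2$. Moreover $\I[f]=\I[f']+\I[f'']$ and $S(f)\ge S(f')$. Therefore
\[
\|f\|_p^2-\I[f]\ge\frac\kappa{39}\big(d(f')^2+\I[f'']\big)\ge\frac\kappa{39}\,d(f)^2 .
\]
This proves Theorem \ref{thm:sphere}, given Lemmas \ref{lem:trace} and \ref{lem:local}.

\section{Local estimates near the extremal functions}

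\subsection{The trace formula}
Let $Y\in\mathcal H_{j,k}$ and $D=N+j+k-1$. The polynomial $\bar\xi_iY-D^{-1}|\xi|^2\partial_{\xi_i}Y$ is harmonic. Hence, on the sphere, $\bar\xi_iY$ is the sum of $Y_i^-=D^{-1}\partial_{\xi_i}Y\in\mathcal H_{j-1,k}$ and some $Y_i^+\in\mathcal H_{j,k+1}$. By Euler's identity and $|\xi|=1$,
\begin{equation}\label{eq:shift}
\sum_{i=1}^N\|Y_i^-\|_2^2=\sum_{i=1}^N\langle\bar\xi_iY,Y_i^-\rangle=\frac jD\|Y\|_2^2,\qquad\sum_{i=1}^N\|Y_i^+\|_2^2=\frac{N+k-1}{D}\|Y\|_2^2 .
\end{equation}
The same holds for $\xi_iY$ with the roles of $j$ and $k$ exchanged.

\begin{proof}[Proof of Lemma \ref{lem:trace}]
The form $\sum_l\I[x_lf]=\frac12\sum_i(\I[\xi_if]+\I[\bar\xi_if])$ is continuous on $L^p$ and invariant under $U(N)$. It is therefore diagonal with respect to the spaces $\mathcal H_{j,k}$. Put $\rho_j=\frac{\alpha+j}{\beta+j}$, so that $\mu_{j+1,k}=\rho_j\mu_{j,k}$. Then
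\[
\rho_k-\rho=\theta\,\frac{k}{\beta+k},\qquad\rho_{j-1}^{-1}-\rho=\theta\,\frac{N+j-1}{\alpha+j-1}.
\]
For $Y\in\mathcal H_{j,k}$, formula \eqref{eq:shift} gives
\[
\sum_i\I[\bar\xi_iY]=\Big(\rho+\frac\theta D\Big[\frac{j(N+j-1)}{\alpha+j-1}+\frac{k(N+k-1)}{\beta+k}\Big]\Big)\I[Y],
\]
where the first fraction in the bracket is absent if $j=0$. Averaging with the formula for $\xi_iY$ proves the identity.

For $j\ge1$ we have $\omega_j\ge(N+j-1)\min\{1,\alpha^{-1}\}$. Hence $\gamma_{j,k}\ge\frac12\min\{1,\alpha^{-1}\}$ whenever $j+k\ge1$. Since $\I[f-f_0]\ge d(f)^2$, the lower bound for $G$ follows.
\end{proof}

\subsection{Bound on \texorpdfstring{$\bb$}{b}}

\begin{proof}[Proof of Lemma \ref{lem:local}(i)]
By density we may assume that $f$ is a polynomial, and after a unitary rotation that $|\bb|=\langle x_1f,Kf\rangle$. Multiplication by $x_1=\frac12(\xi_1+\bar\xi_1)$ changes exactly one of the two degrees by one. As $f$ has no component of degree one, $|\bb|=\langle x_1r,Kr\rangle$. Put $y_{j,k}=\I[r_{j,k}]^{1/2}$, which is zero if $j+k\le1$ or if an index is negative. By \eqref{eq:shift}, the components $r_{j-1,k}$ and $r_{j,k}$ together contribute at most
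\[
\frac{\mu_{j-1,k}+\mu_{j,k}}2\sqrt{\frac jD}\;\|r_{j-1,k}\|_2\|r_{j,k}\|_2=\sqrt{\frac{c_j}{D}}\;y_{j-1,k}\,y_{j,k},\qquad
c_j=\frac{j(N+2j-2)^2}{4(\alpha+j-1)(\beta+j-1)} .
\]
From $\beta\ge N/2$ we get $\frac{\beta+j}{\beta+j-1}\le\frac{N+2j}{N+2j-2}$, and from $N\ge2$ we get $N+2j\le2(N+j-1)$. Thus
\[
c_j\le\frac{j(N+2j-2)(N+2j)}{4(\alpha+j-1)(\beta+j)}\le\frac{j(N+2j-1)(N+j-1)}{2(\alpha+j-1)(\beta+j)}=\frac{\omega_j}2 .
\]
The pair $r_{j,k-1}$, $r_{j,k}$ is treated in the same way. Two applications of the Cauchy-Schwarz inequality give
\[
|\bb|\le\sum_{j+k\ge3}\gamma_{j,k}^{1/2}\,y_{j,k}\big(y_{j-1,k}^2+y_{j,k-1}^2\big)^{1/2}\le G_{\ge3}[f]^{1/2}\big(2\I[r]\big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Bound on the overlap with the extremals}
The next lemma shows that the constant function is the unique nearest extremal to $1+r$ as long as $\Lambda^2\I[r]<1$. Put $\ell=\alpha\beta/N$ and $w(\zeta)=1-\int g_\zeta\,d\xi$.

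\begin{lemma}\label{lem:reach}
The function $w$ is radial and increasing in $|\zeta|$, with $0\le w\le1$ and $w=\ell|\zeta|^2+O(|\zeta|^4)$. If $r\in L^p$ has no components of degree $0$ or $1$, then
\begin{equation}\label{eq:reach}
|\langle g_\zeta,r\rangle|\le\Lambda\,\I[r]^{1/2}\,w(\zeta)\qquad\text{for all }|\zeta|<1 .
\end{equation}
\end{lemma}

\begin{proof}
We may take $\zeta=(|\zeta|,0,\dots,0)$. Put $X=|\zeta|^2/(1-|\zeta|^2)$ and
\[
\phi_0(X)={}_2F_1(\alpha,\beta;N;-X),\qquad\phi_1(X)={}_2F_1(\alpha,\beta;N+1;-X)=N\int_0^1u^{N-1}\phi_0(uX)\,du .
\]
Expand $g_\zeta$ in powers of $\xi_1$ and $\bar\xi_1$, use $\int|\xi_1|^{2j}d\xi=j!/(N)_j$, and apply Pfaff's transformation. This gives
\begin{align*}
\int g_\zeta\,d\xi&=(1-|\zeta|^2)^\alpha\,{}_2F_1(\alpha,\alpha;N;|\zeta|^2)=\phi_0,\\
\int x_1g_\zeta\,d\xi&=\frac\alpha N|\zeta|(1-|\zeta|^2)^\alpha\,{}_2F_1(\alpha,\alpha+1;N+1;|\zeta|^2)=\frac\alpha N|\zeta|\,\phi_1 .
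\end{align*}
Recall that $g_\zeta=Kh_\zeta$, $\mu_{1,0}=\rho$ and $\|x_1\|_2^2=1/(2N)$. Hence the components of $h_\zeta$ of degree $0$ and $1$ contribute to $\I[h_\zeta]=1$ the amounts
\[
(1-w)^2\qquad\text{and}\qquad\Pi=2\ell\,\frac{X\phi_1^2}{1+X},
\]
respectively. By the Cauchy-Schwarz inequality for $\I$, estimate \eqref{eq:reach} follows once we show that $1-(1-w)^2-\Pi\le\Lambda^2w^2$, that is,
\begin{equation}\label{eq:Pi}
\Pi\ge2w-(1+\Lambda^2)w^2 .
\end{equation}

Regard $w=1-\phi_0$ as a function of $X$. Then $w'=\ell v$, where by Euler's transformation and Euler's integral
\[
v={}_2F_1(\alpha+1,\beta+1;N+1;-X)=\frac{\phi_1}{1+X}=\mathbb E\,(1+X\Theta)^{-\alpha-1}.
\]
Here $\Theta$ has the Beta$(\beta+1,\alpha)$ distribution. So $v$ is positive and decreasing with $v(0)=1$, which gives the stated properties of $w$. Chebyshev's inequality for oppositely monotone functions gives
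\[
-v'\le(\alpha+1)\,\mathbb E\big[\Theta(1+X\Theta)^{-\alpha-1}\big]\le\frac{(\alpha+1)(\beta+1)}{N+1}\,v=\Big(\frac1\ell+\frac N{N+1}\Big)w' .
\]
After integration, $v\ge1-(\frac1\ell+\frac N{N+1})w$. The same inequality of Chebyshev gives
\[
-X\phi_1'=N\ell X\int_0^1u^Nv(uX)\,du\le\frac{N\ell X}{N+1}\int_0^1v(uX)\,du=\frac N{N+1}\,w .
\]
Therefore, by \eqref{eq:Lambda},
\[
\Pi'=2\ell v\,(v+2X\phi_1')\ge2w'\big(1-(1+\Lambda^2)w\big).
\]
Integrating from $0$ proves \eqref{eq:Pi}.
\end{proof}

\subsection{Bound on \texorpdfstring{$\tr\mathsf B$}{tr B}}

\begin{proof}[Proof of Lemma \ref{lem:local}(ii)]
Constants in this proof depend only on $n$, $s$ and $L$. Let $F(\tau,\zeta)=\int f_\tau g_\zeta\,d\xi$. Lemma \ref{lem:reach} gives
\begin{equation}\label{eq:F0}
-\Lambda y\le F(0,\zeta)\le1-(1-\Lambda y)w(\zeta)\le1-c|\zeta|^2 .
\end{equation}
Since $\int xf\,d\xi=0$, we have $F(\tau,0)=1$ and
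\[
|F(\tau,\zeta)-F(0,\zeta)|\le L|\tau|\,\|g_\zeta-1\|_q\le C|\tau||\zeta| .
\]
For small $\tau$ it follows that $F(\tau,\zeta)>-1$, and that $F(\tau,\zeta)\ge1$ forces $|\zeta|\le C|\tau|$. Thus $S(f_\tau)^{1/2}=\sup_{|\zeta|\le C|\tau|}F(\tau,\zeta)$.

Define real symmetric $2N\times2N$ matrices $A$ and $B$ by
\[
(\zeta,A\zeta)=N\int r\,|\xi\cdot\bar\zeta|^2\,d\xi,\qquad(\zeta,B\zeta)=N\int r\,\re(\xi\cdot\bar\zeta)^2\,d\xi .
\]
Both have trace zero. The matrix $A$ commutes with multiplication by $i$ and $B$ anticommutes with it, so $\tr AB=0$. Since $2(x,\zeta)^2=|\xi\cdot\bar\zeta|^2+\re(\xi\cdot\bar\zeta)^2$, we have $2N\int f\,xx^T\,d\xi=I+A+B$. The expansion
\[
g_\zeta=1+2\alpha(x,\zeta)-\alpha|\zeta|^2+\alpha^2|\xi\cdot\bar\zeta|^2+\alpha(\alpha+1)\re(\xi\cdot\bar\zeta)^2+O(|\zeta|^3)
\]
now gives
\[
F(\tau,\zeta)=1+\frac\alpha N\big(\zeta,(W+Z)\tau\big)-\ell\,(\zeta,W\zeta)+O(|\zeta|^3+|\tau||\zeta|^2),
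\]
where
\[
W=I-\frac{\alpha A+(\alpha+1)B}{\beta},\qquad Z=\frac{NA+(N+1)B}{\beta},\qquad W+Z=I+A+B .
\]
Comparison with \eqref{eq:F0} as $\zeta\to0$ shows that $W\ge(1-\Lambda y)I$. Maximizing the quadratic part in $\zeta$ and squaring, we obtain the required bound on $S(f_\tau)$ with
\[
\mathsf B=\frac{\rho}{2N}(W+Z)W^{-1}(W+Z).
\]
Let $|\cdot|$ denote the Hilbert-Schmidt norm. As $\tr W=2N$ and $\tr Z=0$,
\begin{equation}\label{eq:trB}
\tr\mathsf B-\rho=\frac\rho{2N}\tr(ZW^{-1}Z)\le\frac{\rho}{2N\beta^2}\cdot\frac{N^2|A|^2+(N+1)^2|B|^2}{1-\Lambda y}.
\end{equation}

It remains to compare this with $G_2[f]$. For a symmetric matrix $M$ with trace zero, $\int(x,Mx)\,xx^T\,d\xi=M/(2N(N+1))$. Hence $r_{1,1}=(N+1)(x,Ax)$ and $r_{2,0}+r_{0,2}=(N+1)(x,Bx)$, and
\[
\|r_{1,1}\|_2^2=\frac{N+1}{2N}|A|^2,\qquad\|r_{2,0}\|_2^2+\|r_{0,2}\|_2^2=\frac{N+1}{2N}|B|^2 .
\]
We have $\gamma_{1,1}=\frac{N}{\alpha(\beta+1)}$, $\mu_{1,1}=\rho^2$, $\gamma_{2,0}=\frac{N+3}{(\alpha+1)(\beta+2)}$ and $\mu_{2,0}=\rho\frac{\alpha+1}{\beta+1}$. Therefore
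\[
\theta G_2[f]=\frac{\kappa\rho}{2N\beta^2}\Big(N(N+1)|A|^2+\frac{\beta(N+3)}{(\beta+2)(N+1)}\,(N+1)^2|B|^2\Big).
\]
For $\beta\ge N/2$ and $N\ge2$,
\[
\frac{\beta(N+3)}{(\beta+2)(N+1)}\ge\frac{N(N+3)}{(N+4)(N+1)}\ge\frac12 .
\]
So the right side of \eqref{eq:trB} is at most $2\theta G_2[f]/(\kappa(1-\Lambda y))$.
\end{proof}

\section{The stability of Sobolev, HLS and log-Sobolev inequalities}

By (F4) we may work on the sphere. Put $\kappa_*=\kappa/40$. Since $\kappa<1$, we have $1+\kappa/39\ge(1-\kappa_*)^{-1}$. Theorem \ref{thm:sphere} therefore implies
\begin{equation}\label{eq:A}
\|f\|_p^2\ge S(f)+\frac{\I[f]-S(f)}{1-\kappa_*},
\end{equation}
or equivalently
\begin{equation}\label{eq:B}
\|f\|_p^2-\I[f]\ge\kappa_*\big(\|f\|_p^2-S(f)\big).
\end{equation}
For the upper bounds we use $Y=\re\xi_1^2\in\mathcal H_{2,0}\oplus\mathcal H_{0,2}$. Note that $\mu_{2,0}=\rho(1-\kappa)$.

\begin{proof}[Proof of Theorem \ref{thm:sob}]
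Let $\E[u]<\infty$ and $\|u\|_q=1$, and put $f=|u|^{q-2}u$, so that $\|f\|_p=\langle f,u\rangle=1$. The map $u\mapsto J_\Phi^{1/q}u\circ\Phi$ preserves the Sobolev deficit and the distance to the extremals, and it replaces $f$ by $f^\Phi$. We may therefore assume that $S(f)=|f_0|^2$. By the Cauchy-Schwarz inequality and \eqref{eq:A},
\[
1=|\langle f,u\rangle|^2\le\Big(|f_0|^2+\frac{\I[f-f_0]}{1-\kappa_*}\Big)\Big(|u_0|^2+(1-\kappa_*)\E[u-u_0]\Big)\le\E[u]-\kappa_*\E[u-u_0].
\]
The constant $u_0$ is an extremal, so $C_{s,Q}\ge\kappa_*$.

For the upper bound take $u=1+\varepsilon Y$. Since $q-1=1/\rho$, its deficit is
\[
\varepsilon^2\big(\mu_{2,0}^{-1}-\rho^{-1}\big)\|Y\|_2^2+o(\varepsilon^2)=\kappa\,\E[\varepsilon Y]+o(\varepsilon^2).
\]
Its squared distance to the extremals is $d(K^{-1}u)^2$. For small $\varepsilon$, Lemma \ref{lem:reach} gives $S(K^{-1}u)=1$, so this equals $\E[\varepsilon Y]$. Hence $C_{s,Q}\le\kappa$.
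\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hls}]
With $\lambda=Q-2s$ we have $\rho\kappa=\frac{2\lambda(Q-\lambda)}{(2Q-\lambda)(2Q-\lambda+4)}$. Assume that $S(f)=|f_0|^2$ and put $r=f-f_0$. We use the uniform convexity inequality
\[
\|a+b\|_p^2+\|a-b\|_p^2\ge2\|a\|_p^2+2(p-1)\|b\|_p^2\qquad(1<p\le2)
\]
of \cite{BCL}, in the same way as \cite{RX}. It shows that $\varepsilon\mapsto\|f_0+\varepsilon r\|_p^2-\rho\varepsilon^2\|r\|_p^2$ is convex. Its right derivative at $0$ is nonnegative, because $\|f_0+\varepsilon r\|_p\ge|f_0|$. Hence $\|f\|_p^2-|f_0|^2\ge\rho\|r\|_p^2$, and \eqref{eq:B} gives $C^{HLS}_{\lambda,Q}\ge\rho\kappa/40$.

For the upper bound take $f=1+\varepsilon Y$ with $\varepsilon>0$. Its deficit is $\varepsilon^2\rho\kappa\|Y\|_2^2+o(\varepsilon^2)$. In computing the distance we need only consider $ch_\zeta$ with $\|f-ch_\zeta\|_p\le\varepsilon\|Y\|_p$. For these, $c=O(1)$ and
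\[
w(\zeta)\le1-(1-w(\zeta))^2\le\I[1-ch_\zeta]\le\|1-ch_\zeta\|_p^2=O(\varepsilon^2),
\]
so $|\zeta|=O(\varepsilon)$. The function $\operatorname{sign}Y$ is orthogonal to $1$ and to each $x_l$. Therefore
\[
\|f-ch_\zeta\|_p\ge\Big|\int(f-ch_\zeta)\operatorname{sign}Y\,d\xi\Big|\ge\varepsilon\|Y\|_1-O(\varepsilon^2).
\]
Finally $\|Y\|_2^2=\frac1{N(N+1)}$ and $\|Y\|_1=\frac2{\pi N}$. Thus $C^{HLS}_{\lambda,Q}\le\frac{\pi^2}4\rho\kappa<\frac52\rho\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Since $K1=1$, inequality \eqref{eq:B} can be written as
\[
\frac{k_s}2\iint\frac{|f(\xi)-f(\eta)|^2}{|1-\xi\cdot\bar\eta|^{N-s}}\,d\xi\,d\eta-\big(\|f\|_2^2-\|f\|_p^2\big)\ge\kappa_*\big(\|f\|_p^2-S(f)\big).
\]
Multiply by $N/s$ and let $s\to0$. By dominated convergence, the first term tends to the first term in the theorem. We have $(2-p)N/s\to2$, so by monotone convergence $\frac Ns(\|f\|_2^2-\|f\|_p^2)$ tends to $\int|f|^2\log(|f|^2/\|f\|_2^2)\,d\xi$. Also $N\kappa_*/s\to\frac{N}{20(N+2)}\ge\frac1{40}$.

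It remains to check that $S(f)\to\sup_\zeta|\langle J_\zeta^{1/2},f\rangle|^2$. As $\|g_\zeta\|_2\le1$, it suffices to do so for bounded $f$. Then $\langle g_\zeta,f\rangle$ converges locally uniformly in $\zeta$. Moreover $\int g_\zeta\,d\xi\le(\int J_\zeta^{1/2}d\xi)^{2/q}$ tends to $0$ as $|\zeta|\to1$, uniformly for small $s$. This gives the convergence. The limit $\|f\|_2^2-\sup_\zeta|\langle J_\zeta^{1/2},f\rangle|^2$ of $\|f\|_p^2-S(f)$ is the infimum in the theorem.
\end{proof}

\end{document}
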